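\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

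\begin{document}

\title[The Parisi ansatz for arbitrary landscapes]{The Parisi ansatz on the exponential scale for generic spin glasses over arbitrary landscapes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to the Parisi ansatz, the states of a spin glass are the leaves of a tree, and the Parisi measure prescribes how fast this tree branches. The general theorems supporting this picture describe typical samples from a Gibbs measure. They do not describe the whole set of configurations of nearly optimal energy.

We prove both parts of the ansatz for this set. Take any function on any subset of a ball of $\R^{D\times N}$, and add a mixed $p$-spin Hamiltonian with generic, possibly very small, coefficients. Above the bottom of the support of the Parisi measure $\mu$, all triples of near-maximizers are ultrametric and their overlap matrices are synchronized. This threshold cannot be lowered in general. Moreover, at every continuity point $s$ of $\mu$ above the threshold, the configurations within $\delta N$ of the maximum form $\exp((\mu([-1,s])+o(1))\delta N)$ clusters at overlap $s$.

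At positive temperature, it follows that violations of ultrametricity or synchronization above the threshold are exponentially unlikely. This covers generic vector spin glasses with non-convex covariance and arbitrary reference measure. The proofs rest on the differentiability of the limit free energy, and use neither a Parisi formula nor the Ghirlanda--Guerra identities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preamble}
Fix an integer $D\ge1$, and let $B_N$ be the closed unit ball of $\R^{D\times N}$ for the Frobenius norm $|\cdot|$. We think of $\si\in B_N$ as a configuration of $N$ spins in $\R^D$, divided by $\sqrt N$. Two configurations have an \emph{overlap matrix} $\si\tau^*\in\R^{D\times D}$ and an \emph{overlap} $\si\cdot\tau=\tr(\si\tau^*)$. We write $S^D_+$ for the cone of symmetric positive semi-definite matrices. A vector spin glass is a centered Gaussian process $K_N$ on $B_N$ such that
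\begin{equation}\label{e.vector}
\E K_N(\si)K_N(\tau)=N\xi(\si\tau^*)
\end{equation}
for some function $\xi$. The Parisi ansatz \cite{MPV} predicts that the states of such a system are organized in a tree, whose branching is governed by the Parisi measure.

Much of what is known about this picture comes from differentiating the limit free energy. For scalar spins, Talagrand \cite{TalPM} obtained the moments of the Parisi measure as derivatives in the coefficients of $\xi$, and deduced its uniqueness for generic $\xi$. Chen and Issa \cite{CI} showed that a strictly convex vector spin glass, enriched by a strictly increasing path, has a unique Parisi measure, which is again a derivative of the free energy. Uniqueness theorems based on convexity are proved in \cite{AC,CIM}. Panchenko proved that the Ghirlanda--Guerra identities force the overlaps of Gibbs samples to be ultrametric \cite{PanUltra}, and that richer identities synchronize the overlap matrices \cite{PanMulti,PanVec}. These identities can be produced in any model by a small perturbation. Aronow and Lopatto \cite{AL} identified the overlap structure of even Ising models without perturbation; see also \cite{EK} for enriched models. The free energy of non-convex vector models is treated in \cite{Ho,CHI}.

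These theorems on overlaps concern typical samples. They give no control on a set of triples of Gibbs probability $e^{-\sqrt N}$, although such a set has the same free energy as three unconstrained copies. For the same reason, they do not describe the set of near-ground states. In specific models, this set is known to \emph{contain} large ultrametric subsets \cite{CHL,Subag,HS}. The question is whether it contains anything else.

Franz, Parisi and Virasoro \cite{FPV} argued, near the critical temperature, that violating ultrametricity has an extensive cost in free energy. Talagrand proposed to prove this by interpolation bounds for coupled copies \cite[Section~15.7]{TalBook}. Panchenko \cite{PanVec} showed that these bounds are sharp, and left open whether they detect ultrametricity. In the spherical $2$-spin model they do not \cite{PT}. Here we answer the question for generic models, with no assumption on the underlying system.

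A \emph{landscape} is a nonempty set $S_N\subset B_N$ together with a function $V_N:S_N\to\R$ that is bounded above. Let $(g_p)_{p\ge1}$ be independent tensors with independent standard Gaussian entries, and set
\[
H_{N,0}(\si)=N|\si|^2,\qquad H_{N,p}(\si)=\sqrt N\,g_p\cdot\si^{\otimes p}\quad(p\ge1).
\]
For $p\geq1$, the covariance of $H_{N,p}$ is $N(\si\cdot\tau)^p$. Let $\cX$ be the Banach space of real sequences $x=(x_p)_{p\ge0}$ with $\sum_p(1+p)^2|x_p|<\infty$. For $x\in\cX$, define
\[
H^x_N=\sum_{p\ge0}x_pH_{N,p},\qquad F_N(x)=\frac1N\E\sup_{S_N}\,(V_N+H_N^x).
\]
The functions $F_N$ are convex and uniformly Lipschitz, by \eqref{e.sup} below. After adding constants to $V_N$ and passing to a subsequence, we can therefore always arrange that
\begin{equation}\label{e.limit}
F_N(x)\longrightarrow F(x)\in\R\qquad\text{for every }x\in\cX.
\end{equation}
We assume \eqref{e.limit} throughout, with $N$ ranging over an infinite set of integers.

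\begin{definition}[Regular points]
A point $x\in\cX$ is \emph{regular} if $x_p>0$ for every $p\ge1$ and the partial derivative $\partial_pF(x)$ exists for every $p\ge0$.
\end{definition}

Take any point of $\cX$ with nonnegative coordinates, and add to its coordinates independent uniform variables on $[0,\iota_p]$, where $(\iota_p)\in\cX$ is positive. By convexity and Fubini's theorem, the result is almost surely regular. In particular, there are regular points arbitrarily close to $0$.

No variational formula is available in this generality. Following the point of view of \cite{TalPM,CI}, we read the Parisi measure from the derivatives of $F$.

\begin{proposition}[Representation of the derivatives]\label{p.measure}
Let $x$ be regular and $d=\partial_0F(x)\in[0,1]$. There is a unique finite measure $\nu$ on $[-d,d]$ such that
\begin{equation}\label{e.nu}
\partial_pF(x)=x_p\int\frac{d^p-r^p}{d-r}\,\nu(\d r)\qquad\text{for every }p\ge1,
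\end{equation}
where the integrand is extended to $r=d$ by continuity.
\end{proposition}

\begin{definition}[Parisi measure]
The \emph{Parisi measure} at $x$ is the measure $\mu(\d r)=(d-r)^{-1}\nu(\d r)$ on $[-d,d)$. We set
\[
\zeta(s)=\mu([-1,s])\quad(s<d),\qquad q_*=\inf\supp\mu,
\]
with $q_*=d$ if $\mu=0$.
\end{definition}

\subsection{Main results}
Fix a regular point $x$. We write $\cH=V_N+H_N^x$ and
\[
\Delta(\si)=\frac1N\Big(\sup_{S_N}\cH-\cH(\si)\Big),\qquad \cM_N(\delta)=\{\si\in S_N:\Delta(\si)\le\delta\}.
\]

\begin{definition}[Defects]
Let $\si^1,\si^2,\si^3\in B_N$ and $R_{ij}=\si^i(\si^j)^*$. This triple is an \emph{$(\eps,\delta)$-defect} if
\[
\tr R_{23}\ge\max(\tr R_{12},\ \tr R_{13},\ q_*-\delta)
\]
and at least one of the following holds:
\begin{enumerate}
\item $|R_{12}-R_{13}|\ge\eps$;
\item $\dist(R_{23},S_+^D)\ge\eps$;
\item $\tr R_{12}\ge q_*-\delta$ and $\dist(R_{23}-R_{12},S_+^D)\ge\eps$.
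\end{enumerate}
\end{definition}

\begin{theorem}[Ultrametricity of all near-maximizers]\label{t.ultra}
For every $\eps>0$ there is $\delta>0$ such that the following holds for all large $N$, with probability at least $1-e^{-\delta N}$. The set $\cM_N(\delta)$ contains no $(\eps,\delta)$-defect, and each of its elements satisfies $||\si|^2-d|<\eps$.
\end{theorem}

In particular, with $\hat R_{ij}=\max(\si^i\cdot\si^j,q_*)$, \emph{every} triple in $\cM_N(\delta)$ satisfies
\begin{equation}\label{e.ultra}
\hat R_{13}\ge\min(\hat R_{12},\hat R_{23})-\sqrt D\,\eps.
\end{equation}
The near-maximizers thus form an approximate forest, with roots at height $q_*$.

Our second result counts the branches of this forest. Let $\cN_N(\delta,s)$ be the largest size of a subset of $\cM_N(\delta)$ in which any two distinct elements have overlap at most $s$.

\begin{theorem}[The Parisi measure counts clusters]\label{t.count}
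Let $s\in(q_*,d)$ and $\eps>0$. For every sufficiently small $\delta>0$, with probability tending to one as $N\to\infty$,
\[
\zeta(s-)-\eps\le\frac{\log\cN_N(\delta,s)}{\delta N}\le\zeta(s)+\eps.
\]
\end{theorem}

This is a rigorous form, at each level of the tree, of the prediction that the Parisi parameter is the slope of the complexity at the ground state \cite{MPV,Monasson}.

Because the landscape is arbitrary, these two theorems imply their counterparts at positive temperature. Let $P_N$ be any probability measure on $B_N$. Let $K_N$ be any continuous centered Gaussian process on $B_N$, independent of $(g_p)$, with $\sup_\si\E K_N(\si)^2=O(N)$. Absorbing the inverse temperature in $K_N$ and $x$, set
\[
Z_N(x)=\int e^{K_N+H_N^x}\,\d P_N,\qquad \d G_N=\frac{e^{K_N+H_N^x}}{Z_N(x)}\,\d P_N.
\]
Along a subsequence, $N^{-1}\E\log Z_N$ converges on $\cX$. In the next statement we work along such a subsequence, and $F$ denotes this limit.

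\begin{theorem}[Positive temperature]\label{t.gibbs}
Let $x$ be regular for $F$. Then \eqref{e.nu} has a unique solution $\nu$, and the associated $\mu$, $\zeta$ and $q_*$ have the following properties.
\begin{enumerate}
\item The law of $\si\cdot\tau$ under $\E G_N^{\otimes2}$ converges to a probability measure on $[-d,d]$ whose restriction to $[-d,d)$ is $\mu$.
\item For every $\eps>0$ there is $\delta>0$ such that, for all large $N$,
\[
\E G_N^{\otimes3}\big((\si^1,\si^2,\si^3)\text{ is an $(\eps,\delta)$-defect}\big)\le e^{-\delta N}.
\]
\item Let $s\in(q_*,d)$ and $\eps>0$, and let $\kappa>0$ be sufficiently small. Draw $n=\lceil e^{\kappa N}\rceil$ independent samples from $G_N$. With probability tending to one, the largest number of them with pairwise overlaps at most $s$ lies between $n^{\zeta(s-)-\eps}$ and $n^{\zeta(s)+\eps}$.
\end{enumerate}
\end{theorem}

\begin{remark}[Vector spin glasses]
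Theorem~\ref{t.gibbs} applies to \eqref{e.vector} with no convexity assumption on $\xi$ and no product structure for $P_N$. The self-overlap correction of \cite{CI} can be absorbed in $P_N$. The resulting model has covariance function $\xi(a)+\sum_{p\ge1}x_p^2(\tr a)^p$. So genericity in the trace alone controls the whole overlap matrix.
\end{remark}

\begin{remark}[Typical samples]
By part (1), typical overlaps are at least $q_*-o(1)$. Part (2) therefore gives another proof of ultrametricity in the usual sense at regular points. For Ising spins and $K_N=0$, the limit in part (1) is the usual Parisi measure \cite[Section~3.7]{PanBook}.
\end{remark}

\begin{remark}[Other disordered systems]
The landscape may be random, provided that it is independent of $(g_p)$ and that \eqref{e.limit} holds in probability; see Lemma~\ref{l.random}. For example, $V_N$ can be a bipartite or Edwards--Anderson Hamiltonian, or the number of satisfied clauses in a random $k$-SAT formula.
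\end{remark}

\begin{remark}[The threshold is needed]
Let $S_N$ consist of three unit vectors with any fixed Gram matrix, and let $V_N=0$. Then $F(x)=x_0$ and $q_*=1$. All three vectors are near-maximizers, and their overlaps can be non-ultrametric while being as close to $1$ as we like. So $q_*$ cannot be replaced by a smaller number.
\end{remark}

\begin{remark}[Scope]
The field $H_N^x$ can be arbitrarily weak, but it is of order $N$. A perturbation of size $o(N)$ has no effect on the scale studied here. We prove nothing about non-generic mixtures such as the Sherrington--Kirkpatrick model, and we obtain no explicit dependence of $\delta$ on $\eps$.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{s.identity} proves Proposition~\ref{p.measure} and an identity satisfied by every system of coupled near-maximizers. Section~\ref{s.dup} contains the main step. By giving one copy a very small weight, we show that any member of a near-optimal tuple can be duplicated. Section~\ref{s.ultra} deduces Theorem~\ref{t.ultra}. The idea of passing from duplication to ultrametricity through barycenters is due to Panchenko \cite{PanUltra}, who derived duplication for typical samples from the Ghirlanda--Guerra identities. Theorem~\ref{t.count} is proved in Section~\ref{s.count}, and Theorem~\ref{t.gibbs} in Section~\ref{s.gibbs}.

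\section{An identity for coupled near-maximizers}\label{s.identity}

We write $H_p=H_{N,p}$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $e^{-cN}$ for large $N$. Here $c>0$ may depend on all parameters other than $N$.

For $p\geq 1$ we have $|\si^{\otimes p}-\tau^{\otimes p}|\le p|\si-\tau|$ on $B_N$. The Sudakov--Fernique inequality gives
\begin{equation}\label{e.sup}
\E\sup_{B_N}|H_p|\le2p\sqrt D\,N.
\end{equation}
As $H_p$ is a homogeneous polynomial, Kellogg's inequality gives $|\nabla H_p|\le p\sup_{B_N}|H_p|$ on $B_N$. Hence the Lipschitz constant of $H_N^x$ is $O(N)$, in expectation and w.o.p.

Partition $B_N$ into $e^{O(N\log N)}$ pieces of diameter at most $1/N$. In each piece that meets $S_N$, keep one point of $S_N$ where $V_N$ is within $1$ of its supremum on the piece. This changes $F_N$ by $O(1/N)$. Replacing a configuration by its representative changes overlaps by $O(1/N)$, and w.o.p.\ increases $\Delta$ by at most $O(1/N)$. It therefore suffices to prove Proposition~\ref{p.measure} and Theorems~\ref{t.ultra} and~\ref{t.count} when
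\begin{equation}\label{e.finite}
\log|S_N|=O(N\log N).
\end{equation}
We assume this until the end of Section~\ref{s.count}.

Let $U$ be a function of $(\Delta(\si))_{\si\in S_N}$ that is $n$-Lipschitz for the supremum norm. Gaussian concentration gives
\begin{equation}\label{e.conc}
\P(|U-\E U|\ge t)\le2\exp\big(-Nt^2/(Cn^2)\big).
\end{equation}

The next lemma is the only place where the differentiability of $F$ is used in Sections~\ref{s.identity} to~\ref{s.count}.

\begin{lemma}\label{l.energy}
Let $\si=\si_N$ be any random element of $S_N$.
\begin{enumerate}
\item For each $p\ge0$ there is a nondecreasing function $\omega_p$, depending only on $F$ and $x$, with $\omega_p(0+)=0$ and
\[
\limsup_{N\to\infty}\Big|\frac{\E H_p(\si)}N-\partial_pF(x)\Big|\le\omega_p\Big(\limsup_{N\to\infty}\E\Delta(\si)\Big).
\]
\item Let $p\ge1$, and let $G$ be a copy of $H_p$ independent of $\cH$. Then, even if $\si$ depends on $G$,
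\[
|\E G(\si)|\le C_pN\sqrt{\E\Delta(\si)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_p$ be the $p$-th coordinate vector of $\cX$. For $t\in\R$, evaluating $\cH+tH_p$ at $\si$ gives
\[
t\,\E H_p(\si)/N\le F_N(x+te_p)-F_N(x)+\E\Delta(\si).
\]
Letting $N\to\infty$ and taking small $t$ of both signs proves (1).

The process $\cH+tG$ has the law of $\cH$ with $x_p$ replaced by $(x_p^2+t^2)^{1/2}$, which exceeds $x_p$ by at most $t^2/(2x_p)$. By \eqref{e.sup},
\[
t\,\E G(\si)/N\le p\sqrt D\,t^2/x_p+\E\Delta(\si).
\]
Optimizing over $t\in\R$ proves (2).
\end{proof}

Consider a nonempty set $T\subset S_N^n$ and a function $W:T\to\R$, both possibly random, and weights $w_1,\dots,w_n\in(0,1]$. The associated \emph{trial measure} is the probability measure on $T$ proportional to $e^{N\mathcal U}$, where
\[
\mathcal U(\si^1,\dots,\si^n)=W(\si^1,\dots,\si^n)+\sum_{l=1}^nw_l\cH(\si^l).
\]
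We denote by $(\si^l)_{l\le n}$ and $(\tau^l)_{l\le n}$ two independent samples, and by $\la\cdot\ra$ their average. Probabilities $\P$ include the randomness of these samples. By \eqref{e.finite}, for fixed $\rho>0$ and large $N$,
\begin{equation}\label{e.cold}
\la\mathcal U\ra\ge\max_T\mathcal U-Cn\log N,\qquad \big\la\1\{\mathcal U\le\max_T\mathcal U-\rho N\}\big\ra\le e^{-\rho N^2/2}.
\end{equation}
For $f\in C^2([-1,1])$, set
\[
\Lambda_i(f)=N\sum_{l=1}^nw_l\,\E\big\la f(\si^i\cdot\si^l)-f(\si^i\cdot\tau^l)\big\ra,\qquad \chi_l=\frac N2\,\E\la|\si^l-\tau^l|^2\ra.
\]

\begin{lemma}\label{l.ibp}
For every trial measure,
\begin{equation}\label{e.C2}
|\Lambda_i(f)|\le(\|f'\|_\infty+\|f''\|_\infty)\sum_{l=1}^nw_l\sqrt{\chi_i\chi_l}.
\end{equation}
If $(T,W)$ is independent of $(g_p)$, then for every $p\ge1$,
\begin{equation}\label{e.ibp}
x_p\Lambda_i(r^p)=\E\la H_p(\si^i)\ra/N.
\end{equation}
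\end{lemma}

\begin{proof}
Identity \eqref{e.ibp} is Gaussian integration by parts. For \eqref{e.C2}, exchange the two samples. The expectation in the $l$-th term of $\Lambda_i(f)$ is then one half of the expectation of
\[
f(\si^i\cdot\si^l)-f(\si^i\cdot\tau^l)-f(\tau^i\cdot\si^l)+f(\tau^i\cdot\tau^l).
\]
This equals $\int_0^1\int_0^1\partial_s\partial_tf(u_s\cdot v_t)\,\d s\,\d t$, where $u$ and $v$ are the segments from $\tau^i$ to $\si^i$ and from $\tau^l$ to $\si^l$. Its absolute value is at most $(\|f'\|_\infty+\|f''\|_\infty)|\si^i-\tau^i||\si^l-\tau^l|$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.measure}]
The integrands in \eqref{e.nu} span the polynomials, which gives uniqueness.

For existence, split $S_N$ into at most $N$ sets on each of which $|\si|^2$ varies by at most $1/N$. By \eqref{e.conc} and a union bound, one of these deterministic sets $T$ satisfies $\E\min_T\Delta\to0$. Take the trial measure on $T$ with $n=1$, $w_1=1$ and $W=0$. By \eqref{e.cold}, $\E\la\Delta(\si)\ra\to0$. Lemma~\ref{l.energy}(1) with $p=0$ shows that $|\si|^2\to d$ uniformly on $T$. With $p\geq1$ and \eqref{e.ibp}, it shows that $\Lambda_1(r^p)\to\partial_pF(x)/x_p$.

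The measures
\[
\nu_N(\cdot)=\frac N2\,\E\big\la|\si-\tau|^2\,\1\{\si\cdot\tau\in\cdot\}\big\ra
\]
have mass $\chi_1=\Lambda_1(r)$, which is bounded. Let $m=(|\si|^2+|\tau|^2)/2$. By symmetry and Taylor's formula,
\[
\Lambda_1(r^p)=N\E\la m^p-(\si\cdot\tau)^p\ra+O(1/N).
\]
Since $m-\si\cdot\tau=|\si-\tau|^2/2$ and $m\to d$ uniformly, any weak limit point of $\nu_N$ satisfies \eqref{e.nu}.
\end{proof}

Define
\[
\Lambda(f)=\int\frac{f(d)-f(r)}{d-r}\,\nu(\d r).
\]
If $f=1$ near $d$, then $\Lambda(f)=\int(1-f)\,\d\mu$.

\begin{lemma}\label{l.identity}
Consider a sequence of trial measures with fixed $n$ and fixed weights, and with $(T,W)$ independent of $(g_p)$. If $\E\la\Delta(\si^i)\ra\to0$ and $\chi_1,\dots,\chi_n$ are bounded, then $\Lambda_i(f)\to\Lambda(f)$ for every $f\in C^2([-1,1])$.
\end{lemma}

\begin{proof}
For polynomials, this follows from \eqref{e.ibp}, Lemma~\ref{l.energy}(1) and \eqref{e.nu}. Polynomials are dense in $C^2([-1,1])$, so \eqref{e.C2} gives the general case.
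\end{proof}

\section{Duplication of near-maximizers}\label{s.dup}

The \emph{pattern} of a tuple $(\si^1,\dots,\si^n)$ is the array of matrices $(\si^i(\si^j)^*)_{i,j\le n}$.

\begin{definition}[Attainable patterns]
An array $Q=(Q_{ij})_{i,j\le n}$ is \emph{attainable} if, along a subsequence, there are deterministic nonempty sets $T_N\subset S_N^n$ whose patterns converge uniformly to $Q$ and such that
\[
\E\min_{T_N}\sum_{l=1}^n\Delta(\si^l)\longrightarrow0.
\]
\end{definition}

Attainability is preserved by permuting or deleting indices. By a diagonal argument, it is also preserved by limits. Lemma~\ref{l.energy}(1) with $p=0$ shows that every attainable pattern has $\tr Q_{ii}=d$.

\begin{lemma}\label{l.compact}
Let $\cC$ be a compact set of arrays of size $n$, none of which is attainable. There is $\delta>0$ such that, w.o.p., no tuple in $\cM_N(\delta)^n$ has its pattern within distance $\delta$ of $\cC$.
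\end{lemma}

\begin{proof}
Let $Q\in\cC$. There is $\rho>0$ such that, for large $N$, the set $T$ of tuples with pattern within $2\rho$ of $Q$ either is empty or satisfies $\E\min_T\sum_l\Delta(\si^l)\ge\rho$. By \eqref{e.conc}, this minimum exceeds $\rho/2$ w.o.p. It remains to cover $\cC$ by finitely many of the open balls of center $Q$ and radius $\rho$.
\end{proof}

A tuple nearly attains the value $\sum_lw_l\sup\cH$ exactly when each of its members is a near-maximizer, whatever the positive weights. So Lemma~\ref{l.identity} gives the same limit for all weights. If $w_n$ is very small, the last copy must fluctuate much more often than the others in order to produce this limit. This regime is reminiscent of the Franz--Parisi potential \cite{FP}.

\begin{proposition}[Duplication]\label{p.dup}
Let $Q$ be an attainable pattern of size $n\ge2$, and let
\[
a=\max(q_*,\ \tr Q_{1n},\dots,\tr Q_{n-1,n}).
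\]
Then $Q$ extends to an attainable pattern of size $n+1$ with
\[
Q_{l,n+1}=Q_{ln}\quad\text{for all }l<n,\qquad \tr Q_{n,n+1}\le a.
\]
\end{proposition}

\begin{proof}
If $a\ge d$, we repeat the last configuration. Assume that $a<d$, and fix $s\in(a,d)$ and $\rho>0$. Let $\cC$ be the compact set of extensions of $Q$ whose entries have norm at most $1$ and satisfy
\[
|Q_{l,n+1}-Q_{ln}|\le\rho\quad\text{for all }l<n,\qquad\tr Q_{n,n+1}\le s.
\]
It suffices to find an attainable pattern in $\cC$, since we can then let $s\downarrow a$ and $\rho\downarrow0$.

Let $T=T_N$ be as in the definition of attainability. Define $t=t_N>0$ by
\[
t^2=\E\min_T\sum_l\Delta(\si^l)+N^{-1/2},
\]
so that $t\to0$. Let $G^1,\dots,G^n$ be independent copies of $H_1$, independent of $(g_p)$. Fix $w\in(0,1)$, and consider the trial measure with
\[
w_1=\dots=w_{n-1}=1,\qquad w_n=w,\qquad W=t\sum_{l=1}^nG^l(\si^l).
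\]
In this proof, the constants $C$ depend neither on $w$ nor on $N$.

\smallskip
\noindent Step 1. We show that $\E\la\Delta(\si^l)\ra\to0$ for every $l$, and that for large $N$,
\begin{equation}\label{e.chi}
\chi_l\le Cw^{-1/2}\quad(l<n),\qquad\chi_n\le Cw^{-1}.
\end{equation}

\noindent Let $\delta_l=\E\la\Delta(\si^l)\ra$. Bound $\max_T\mathcal U$ from below by its value at a minimizer of $\sum_l\Delta(\si^l)$. This minimizer is independent of $W$. By \eqref{e.cold} and Lemma~\ref{l.energy}(2),
\[
\sum_lw_l\delta_l\le t^2+\frac tN\sum_l\E\la G^l(\si^l)\ra\le t^2+Ct\sum_l\sqrt{\delta_l}\le t^2+\frac{Ct}{\sqrt w}\Big(\sum_lw_l\delta_l\Big)^{1/2}.
\]
Hence $\sum_lw_l\delta_l\le Ct^2/w$. Integration by parts in $G^l$ gives $\E\la G^l(\si^l)\ra=Nt\chi_l$. Lemma~\ref{l.energy}(2) then gives $\chi_l\le C\sqrt{\delta_l}/t$, which proves \eqref{e.chi}.

\smallskip
\noindent Step 2. We show that there is $\lambda>0$, independent of $w$, such that for large $N$,
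\begin{equation}\label{e.moves}
N\,\P(\si^n\cdot\tau^n\le s)\ge\lambda/w.
\end{equation}

\noindent Fix $a'\in(a,s)$ and a smooth $f:[-1,1]\to[0,1]$ equal to $0$ on $[-1,a']$ and to $1$ on $[s,1]$. Since $a'>q_*$, we have $\Lambda(f)\ge\zeta(a')>0$. For large $N$ and $l<n$, we have $f(\si^n\cdot\si^l)=0$ everywhere on $T$. The terms $l<n$ of $\Lambda_n(f)$ are therefore nonpositive, and
\[
\Lambda_n(f)\le Nw\,\E\la1-f(\si^n\cdot\tau^n)\ra\le Nw\,\P(\si^n\cdot\tau^n\le s).
\]
By Step~1 and Lemma~\ref{l.identity}, the left side tends to $\Lambda(f)$. We take $\lambda=\Lambda(f)/2$.

\smallskip
\noindent Step 3. We find an attainable pattern in $\cC$.

\noindent By \eqref{e.chi} and Markov's inequality,
\[
N\,\P\Big(\max_{l<n}|\si^l-\tau^l|>\rho\Big)\le C\rho^{-2}w^{-1/2}.
\]
Fix $w$ so small that $\lambda/w-C\rho^{-2}w^{-1/2}\ge1$. By \eqref{e.moves}, with probability at least $1/N$,
\[
\si^n\cdot\tau^n\le s\qquad\text{and}\qquad\max_{l<n}|\si^l-\tau^l|\le\rho.
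\]
On this event, $\si^l(\tau^n)^*$ is within $\rho$ of $\tau^l(\tau^n)^*=Q_{ln}+o(1)$ for each $l<n$. So the pattern of $(\si^1,\dots,\si^n,\tau^n)$ is within $o(1)$ of $\cC$.

Fix $\delta>0$. W.o.p., we have $\min_T\sum_l\Delta(\si^l)\le w\delta/4$ and $\max_T|W|\le w\delta N/8$. By \eqref{e.cold}, both samples then lie in $\cM_N(\delta)^n$ w.o.p. Thus, with probability at least $1/(2N)$, some tuple in $\cM_N(\delta)^{n+1}$ has its pattern within $\delta$ of $\cC$. As $\delta$ is arbitrary, Lemma~\ref{l.compact} completes the proof.
\end{proof}

\section{Ultrametricity and synchronization}\label{s.ultra}

We now apply the barycenter argument of \cite{PanUltra} to matrix-valued patterns.

\begin{lemma}\label{l.triple}
Let $Q$ be an attainable pattern of size $3$ such that
\[
\tr Q_{23}\ge\max(\tr Q_{12},\tr Q_{13},q_*).
\]
Then $Q_{12}=Q_{13}$ and $Q_{23}\in S_+^D$. If moreover $\tr Q_{12}\ge q_*$, then $Q_{23}-Q_{12}\in S_+^D$.
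\end{lemma}

\begin{proof}
Let $b=\tr Q_{23}$ and $m\ge2$.

\smallskip
\noindent Step 1. We prove the first assertion.

\noindent We construct an attainable pattern indexed by three groups $I_1=\{1\}$, $I_2$, $I_3$, with $|I_2|=|I_3|=m$, that has two properties. Every entry between $I_i$ and $I_j$ equals $Q_{ij}$ when $i\ne j$, and every off-diagonal entry inside a group has trace at most $b$. These properties hold for $Q$. They are preserved when Proposition~\ref{p.dup} is applied to an element of $I_2$ or $I_3$, because the value of $a$ for such an element is $b$. So the pattern exists by induction.

This pattern is a positive semi-definite block matrix. We can write it as $(u^k(u^l)^*)_{k,l}$, for matrices $u^k$ with $D$ rows and $|u^k|\le1$. Let $\bar u^i$ be the average of the $u^k$ over $I_i$. Then
\[
|\bar u^2|^2\le b+\frac2m,\qquad|\bar u^3|^2\le b+\frac2m,\qquad\bar u^2\cdot\bar u^3=b.
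\]
Hence $|\bar u^2-\bar u^3|^2\le4/m$. It follows that
\[
Q_{12}-Q_{13}=\bar u^1(\bar u^2-\bar u^3)^*=O(m^{-1/2}),\qquad Q_{23}=\bar u^2(\bar u^2)^*+O(m^{-1/2}).
\]
We let $m\to\infty$.

\smallskip
\noindent Step 2. We prove the second assertion.

\noindent Let $a=\tr Q_{12}=\tr Q_{13}\ge q_*$. Starting again from $Q$, duplicate the first index until $|I_1|=m$. Off-diagonal entries inside $I_1$ then have trace at most $a$. For distinct $k,l\in I_1$, Step~1 applies to the indices $(k,l,2)$. It shows that the entry $(k,l)$ equals $Q_{12}$ and that $Q_{12}$ is symmetric.

Now enlarge $I_2$ and $I_3$ as in Step~1. We have $\bar u^1(\bar u^1)^*=Q_{12}+O(1/m)$, and so
\[
(\bar u^2-\bar u^1)(\bar u^2-\bar u^1)^*=Q_{23}-Q_{12}+O(m^{-1/2}).
\]
The left side belongs to $S^D_+$, and we let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.ultra}]
Let $\cC_\delta$ be the set of arrays of size $3$, with entries of norm at most $1$, that satisfy the inequalities defining an $(\eps,\delta)$-defect. These compact sets decrease to $\cC_0$ as $\delta\downarrow0$. So any neighborhood of $\cC_0$ contains $\cC_\delta$ for small $\delta$. By Lemma~\ref{l.triple}, $\cC_0$ contains no attainable pattern. Apply Lemma~\ref{l.compact} to $\cC_0$, and also to the arrays of size $1$ with $|Q_{11}|\le1$ and $|\tr Q_{11}-d|\ge\eps$. Decreasing $\delta$ if necessary gives the theorem.
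\end{proof}

\section{Counting clusters of near-maximizers}\label{s.count}

The plan is to give independent random bonuses to the clusters. Such bonuses determine how often two samples fall in different clusters, while Section~\ref{s.identity} says that this frequency is fixed by $\zeta$. To keep integration by parts available, the clusters must be defined without looking at all of the disorder.

Let $\eta\in(0,1)$. For $p\ge1$, write
\[
H_p=\sqrt{1-\eta}\,H_p'+\sqrt\eta\,H_p'',
\]
where $(H_p')$ and $(H_p'')$ are independent copies of $(H_p)$. Set $H''=\sum_{p\ge1}x_pH_p''$ and $\cH'=\cH-\sqrt\eta H''$. Let $\E''$ denote expectation in $(H_p'')$ alone.

\begin{lemma}[Cells]\label{l.cells}
Let $q_*<s_1<s_2<s_3<d$ and $\gamma>0$. For every sufficiently small $\eta$, there are a nonempty set $A\subset S_N$, a partition of $A$ into cells, and a coloring of the cells, all depending only on $(H_p')$, with the following properties. The variable $\max_A\Delta$ is bounded in $L^2$, and w.o.p.:
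\begin{enumerate}
\item $\cM_N(\eta)\subset A$, and $|\si|^2\ge s_3$ on $A$;
\item there are at most $e^{\gamma\eta N}$ colors;
\item two points of the same cell have overlap larger than $s_1$;
\item two points in distinct cells of the same color have overlap smaller than $s_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants $C_0$ and $C$ below depend only on $x$ and $D$.

\smallskip
\noindent Step 1. We construct $A$ and bound its metric entropy.

\noindent Let $\cH_t=\cH'+t\sqrt\eta H''$ and $m(t)=N^{-1}\max\cH_t$. The process $\cH_t$ has the law of $\cH$ with each $x_p$, $p\geq1$, multiplied by $(1-\eta+t^2\eta)^{1/2}$. By \eqref{e.sup} and Gaussian concentration, w.o.p.\ each of $m(-1)$, $m(0)$, $m(1)$, $m(2)$ and $\E''m(1)$ is within $C_0\eta$ of $F_N(x)$. Define
\[
A=\big\{\si\in S_N:\cH'(\si)/N\ge m(0)-(4C_0+2)\eta\big\}.
\]
The identities $\cH_0=2\cH_1-\cH_2$ and $\cH_1=2\cH_0-\cH_{-1}$ show that w.o.p.
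\begin{equation}\label{e.sandwich}
\cM_N(\eta)\subset A\subset\cM_N(C\eta).
\end{equation}
We always have $\max_A\Delta\le C+2N^{-1}\max|H''|$, which is bounded in $L^2$. Moreover, w.o.p.,
\[
\sqrt\eta\,\E''\max_AH''\le N\big(\E''m(1)-m(0)+C\eta\big)\le C\eta N.
\]
Let $\rho=(s_2-s_1)/10$, and let $Z$ be a maximal $\rho$-separated subset of $A$. The canonical distance of $H''$ is at least $x_1\sqrt N|\si-\tau|$. By Sudakov's minoration, w.o.p.\ $\log|Z|\le C\eta N/\rho^2$. Fix an integer $k$, independent of $\eta$, with $C/(\rho^2k)<\gamma$.

\smallskip
\noindent Step 2. We construct the cells.

\noindent We use a classical ball-growing procedure; see \cite{LS}. Join $z,z'\in Z$ by an edge when $z\cdot z'\ge s_1+5\rho$. The cells of each color are produced in one round, which starts with the graph induced on the uncolored vertices.

Pick a vertex, and let $Z_j$ be the ball of radius $j$ around it in the current graph. Since $|Z_k|\le|Z|$, there is $j<k$ with $|Z_{j+1}|\le|Z|^{1/k}|Z_j|$. Declare $Z_j$ a cell, remove $Z_{j+1}$ from the current graph, and repeat until this graph is empty.

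The cells of one round are pairwise non-adjacent. They cover at least a fraction $|Z|^{-1/k}$ of the vertices that were uncolored. The number of rounds is thus at most $1+|Z|^{1/k}\log|Z|$, which gives (2). Assign each point of $A$ to the cell of a nearest point of $Z$. Moving two points to their nearest points changes their overlap by at most $2\rho$, which gives (4).

For small $\eta$, Theorem~\ref{t.ultra} and \eqref{e.sandwich} give (1). They also show that w.o.p.\ \eqref{e.ultra} holds on $A$ with error $\rho/k$. Two distinct vertices of a cell are joined by a path of length at most $2k$, so their overlap is at least $s_1+3\rho$. The overlap of a vertex with itself is at least $s_3$. This gives (3).
\end{proof}

For the rest of this section, trial measures have $n=1$ and $w_1=1$, and $(T,W,(H'_p))$ is independent of $(H''_p)$.

\begin{lemma}[Stability]\label{l.stable}
Let $q_*<u<v<d$ and $\eps>0$. There is $\theta\in(0,1)$ such that the following holds for every $\eta\in(0,1)$. If $|\si|^2\ge v$ on $T$ w.o.p., and $\limsup_N\E\la\Delta(\si)\ra\le\theta\eta$, then
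\[
\liminf_{N\to\infty}N\,\P(\si\cdot\tau\le v)\ge\zeta(u)-\eps,\qquad\limsup_{N\to\infty}N\,\P(\si\cdot\tau\le u)\le\zeta(v)+\eps.
\]
\end{lemma}

\begin{proof}
The process $G_p=\sqrt{1-\eta}H_p''-\sqrt\eta H_p'$ is a copy of $H_p$ independent of $\cH$, and $H_p''=\sqrt\eta H_p+\sqrt{1-\eta}\,G_p$. Integration by parts in $H_p''$ gives
\[
x_p\Lambda_1(r^p)=\frac{\E\la H_p''(\si)\ra}{N\sqrt\eta}=\frac{\E\la H_p(\si)\ra}N+\sqrt{\frac{1-\eta}\eta}\,\frac{\E\la G_p(\si)\ra}N.
\]
By Lemma~\ref{l.energy},
\[
\limsup_{N\to\infty}x_p|\Lambda_1(r^p)-\Lambda(r^p)|\le\omega_p(\theta)+C_p\sqrt\theta.
\]
In particular, $\limsup_N\chi_1=\limsup_N\Lambda_1(r)$ is bounded uniformly in $\eta$ and in small $\theta$.

Fix a smooth $f:[-1,1]\to[0,1]$ equal to $0$ on $[-1,u]$ and to $1$ on $[v,1]$. By \eqref{e.C2} and polynomial approximation, $\limsup_N|\Lambda_1(f)-\Lambda(f)|\le\eps$ when $\theta$ is small. Finally, $\zeta(u)\le\Lambda(f)\le\zeta(v)$ and $\Lambda_1(f)=N\E\la1-f(\si\cdot\tau)\ra+o(1)$.
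\end{proof}

We now define the bonuses. Let $T$ be a union of cells, let $a>0$, and let $J$ be an integer with $\log J=O(N)$. Give each cell an independent uniform \emph{label} in $\{1,\dots,J\}$, and let $j(\si)$ be the label of the cell of $\si$. Let $Y_1,\dots,Y_J$ be independent standard Gumbel variables, with density $\exp(-y-e^{-y})$. Set
\begin{equation}\label{e.bonus}
W(\si)=Y_{j(\si)}/a.
\end{equation}
For fixed $\rho>0$, w.o.p.\ all the $Y_j$ lie in $[-\rho N,\log J+\rho N]$. For $c_j\ge0$ not all zero, $\max_j(\log c_j+Y_j)-\log\sum_jc_j$ is a standard Gumbel variable.

Let $p_j=\la\1\{j(\si)=j\}\ra$. Then $\partial p_j/\partial Y_j=(N/a)p_j(1-p_j)$. Integration by parts shows that the expectation of this derivative is $\E[(1-e^{-Y_j})p_j]$. Summing over $j$ gives
\begin{equation}\label{e.gumbel}
N\,\P\big(j(\si)\ne j(\tau)\big)=a\big(1-\E\la e^{-aW(\si)}\ra\big).
\end{equation}

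\begin{proof}[Proof of Theorem~\ref{t.count}]
Fix $\iota\in(0,1/10)$. For an integer $n=n_N$, consider the minimum of $\max\Delta$ over the $n$-element subsets of $S_N$ with pairwise overlaps at most $s$. If such subsets exist, this is a $1$-Lipschitz function of $\Delta$. By \eqref{e.conc},
\begin{equation}\label{e.boost}
\P(\cN_N(\delta,s)\ge n)\ge N^{-2}\quad\Longrightarrow\quad\cN_N((1+\iota)\delta,s)\ge n\ \text{ w.o.p.}
\end{equation}

\smallskip
\noindent Step 1. Let $0<a<\zeta(s-)$. We show that for all small $\delta$, w.o.p.,
\[
\cN_N((1+\iota)\delta,s)\ge e^{(1-3\iota)a\delta N}.
\]

\noindent Choose $q_*<u<v<s$ with $\zeta(u)>a$. Take $\theta$ from Lemma~\ref{l.stable} with error $(\zeta(u)-a)/2$. Set $\eta=\delta/\theta$, and apply Lemma~\ref{l.cells} with $s_1=v$, $s_2=s$, any $s_3\in(s,d)$, and $\gamma=\iota a\theta$. We use the trial measure with $T=A$, the bonus \eqref{e.bonus}, and $J=\lceil e^{(1-\iota)a\delta N}\rceil$.

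W.o.p., $A$ contains a maximizer of $\cH$ and the oscillation of $W$ is at most $(1-\iota/2)\delta N$. By \eqref{e.cold}, the samples lie in $\cM_N(\delta)$ w.o.p. Hence $\limsup_N\E\la\Delta(\si)\ra\le\delta=\theta\eta$, and Lemma~\ref{l.stable} gives
\[
\liminf_{N\to\infty} N\,\P(\si\cdot\tau\le v)>a.
\]
Call a cell \emph{active} if it meets $\cM_N(\delta)$, and \emph{crowded} if it is active and shares its label with another active cell. Outside an exponentially unlikely event, samples with overlap at most $v$ lie in distinct active cells. By \eqref{e.gumbel}, their labels differ with probability at most $a/N$. So there is $c>0$ such that, for large $N$,
\begin{equation}\label{e.crowded}
\P(\text{the cell of $\si$ is crowded})\ge c/N.
\end{equation}

Let $\rho_N=e^{-\iota a\delta N}$. Condition on the Gaussian disorder, and suppose that there are at most $\rho_NJ$ active cells. Each is crowded with probability at most $\rho_N$. Let $\Sigma_1$ and $\Sigma_2$ be the sums of $\exp(a\max_{\Gamma}\cH)$ over the crowded cells $\Gamma$ and over the other active cells, respectively. By Markov's inequality, $\Sigma_1\le\sqrt{\rho_N}(\Sigma_1+\Sigma_2)$ outside an event of probability $\sqrt{\rho_N}$.

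Now condition also on the labels. The maximum of $a(W+\cH)$ over crowded cells is at most $\log\Sigma_1$ plus a standard Gumbel variable. Its maximum over the other active cells equals $\log\Sigma_2$ plus a standard Gumbel variable. W.o.p., the second maximum exceeds the first by at least $\iota a\delta N/4$. By \eqref{e.cold}, the cell of $\si$ is then crowded only with exponentially small probability.

Comparing with \eqref{e.crowded}, we find that there are more than $\rho_NJ$ active cells with probability at least $c/(2N)$. W.o.p.\ there are at most $e^{\iota a\delta N}$ colors. Choose one point of $\cM_N(\delta)$ in each active cell of the color that has the most active cells. This gives $\cN_N(\delta,s)\ge e^{(1-3\iota)a\delta N}$ with probability at least $c/(3N)$. We conclude by \eqref{e.boost}.

\smallskip
\noindent Step 2. Let $a>\zeta(s)$. We show that for all small $\delta$,
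\[
\P\big(\cN_N(\delta,s)\ge e^{(1+5\iota)a\delta N}\big)\longrightarrow0.
\]

\noindent Choose $s<u<v<d$ with $\zeta(v)<a$. Take $\theta$ from Lemma~\ref{l.stable} with error $(a-\zeta(v))/2$. Set $\eta=2\delta/\theta$. Apply Lemma~\ref{l.cells} with $(s_1,s_2,s_3)=(s,u,v)$ and with $\gamma$ small in terms of $\iota$, $a$, $\theta$ and $x$. Let $J=\lceil e^{(1+4\iota)a\delta N}\rceil$.

Suppose that the claim fails. By \eqref{e.boost}, along a subsequence, w.o.p.\ $\cM_N((1+\iota)\delta)$ contains $e^{(1+5\iota)a\delta N}$ points with pairwise overlaps at most $s$. They lie in distinct cells. If $\gamma\eta<\iota a\delta$, at least $J$ of these cells have the same color.

For each color $\ell$ with at least $J$ cells, let $U_\ell$ be the $J$-th smallest of the numbers $\min_\Gamma\Delta$, where $\Gamma$ ranges over the cells of color $\ell$. We have shown that $\min_\ell U_\ell\le(1+\iota)\delta$ w.o.p. As a function of the Gaussian coefficients of $(H''_p)$, each $U_\ell$ is $C\sqrt{\eta/N}$-Lipschitz. Conditionally on $(H'_p)$, and when there are at most $e^{\gamma\eta N}$ colors, the probability that $|U_\ell-\E''U_\ell|>\iota\delta/2$ for some $\ell$ is at most
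\[
2\exp\big(\gamma\eta N-\iota^2\theta^2\eta N/C\big).
\]
This is exponentially small when $\gamma$ is small.

Let $T$ be the union of the cells of a color that minimizes $\E''U_\ell$, with $T=A$ if no color has $J$ cells. This set depends only on $(H_p')$. W.o.p., it contains $J$ cells that meet $\cM_N((1+2\iota)\delta)$.

Use the trial measure on $T$ with the bonus \eqref{e.bonus}. W.o.p., those $J$ cells carry at least $J/2$ distinct labels, and the largest of the corresponding $Y_j$ is at least $\log J-\iota a\delta N/2$. Thus, w.o.p.,
\[
\max_T(W+\cH)\ge\max_{S_N}\cH+\tfrac32\iota\delta N.
\]
By \eqref{e.cold}, a sample satisfies $W(\si)\ge N\Delta(\si)+\iota\delta N$ w.o.p. This has two consequences.

First, $\max W\le2\delta N$ w.o.p., so $\limsup_N\E\la\Delta(\si)\ra\le2\delta=\theta\eta$. Lemma~\ref{l.stable} gives
\begin{equation}\label{e.less}
\limsup_{N\to\infty}N\,\P(\si\cdot\tau\le u)<a.
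\end{equation}
Second, $e^{-aW(\si)}$ is exponentially small w.o.p. It is always at most $\max_je^{-Y_j}$, whose $L^2$ norm is $O(N)$. So $\E\la e^{-aW(\si)}\ra\to0$, and \eqref{e.gumbel} gives $N\,\P(j(\si)\ne j(\tau))\to a$. But w.o.p., points of $T$ with distinct labels lie in distinct cells of one color and have overlap smaller than $u$. This contradicts \eqref{e.less}.

\smallskip
The theorem follows from the two steps, by taking $\iota$ small and $a$ close to $\zeta(s-)$ and to $\zeta(s)$, respectively.
\end{proof}

\section{Random landscapes and Gibbs measures}\label{s.gibbs}

For a random landscape independent of $(g_p)$, we define $F_N$ by averaging over $(g_p)$ only.

\begin{lemma}\label{l.random}
Suppose that $F_N(y)\to F(y)$ in probability for every $y\in\cX$, where $F$ is deterministic, and let $x$ be regular for $F$. Then Proposition~\ref{p.measure} holds, and the conclusions of Theorems~\ref{t.ultra} and~\ref{t.count} hold with probability tending to one.
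\end{lemma}

\begin{proof}
The functions $F_N$ are uniformly Lipschitz and $\cX$ is separable. So there are sets of landscapes, of probability tending to one, such that every sequence chosen from them satisfies \eqref{e.limit}. Any such sequence gives Proposition~\ref{p.measure}.

Suppose that one of the two conclusions fails for some $\eps$. Then there are $\delta_k\downarrow0$ and $c_k>0$ such that the conclusion with $\delta_k$ fails with probability at least $c_k$ for infinitely many $N$. For each large such $N$, one of the landscapes above has conditional failure probability at least $c_k/2$. Choose a sequence of these deterministic landscapes, with increasing $N$, in which each $k$ occurs infinitely often. This sequence contradicts the corresponding theorem.
\end{proof}

We finish by representing Gibbs samples as the successive maximizers of a random landscape. This is the classical Gumbel representation; see for example \cite{MTM}.

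\begin{proof}[Proof of Theorem~\ref{t.gibbs}]
Given $K_N$, let $(\si_k,t_k)_{k\ge1}$ be a Poisson process on $B_N\times(0,\infty)$ with intensity $e^{K_N}\d P_N\otimes\d t$, independent of $(g_p)$. Set
\[
S_N=\{\si_k:k\ge1\},\qquad V_N(\si)=\max\{-\log t_k:\si_k=\si\}.
\]
Given $K_N$ and $(g_p)$, the points $(\si_k,Z_N(x)t_ke^{-H_N^x(\si_k)})$ form a Poisson process with intensity $G_N\otimes\d t$. List them as $(\si^k,\Gamma_k)$ with $\Gamma_1<\Gamma_2<\cdots$. The $\si^k$ are independent samples from $G_N$, and the $\Gamma_k$ are the arrival times of an independent Poisson process of rate one. Moreover,
\[
\sup_{S_N}\cH=\log Z_N(x)-\log\Gamma_1,\qquad\cM_N(\delta)=\{\si^k:\Gamma_k\le e^{\delta N}\Gamma_1\}.
\]
The first identity is valid at every point of $\cX$. By Gaussian concentration of $\log Z_N$, it shows that $F_N\to F$ pointwise in probability. So Lemma~\ref{l.random} applies. The second identity shows that, with probability tending to one,
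\begin{equation}\label{e.samples}
\{\si^k:k\le e^{\delta N}/N\}\subset\cM_N(\delta)\subset\{\si^k:k\le Ne^{\delta N}\}.
\end{equation}

Since $\si^1$ maximizes $\cH$, we have $|\si^1|^2\to d$ in probability. By convexity and Gaussian integration by parts, for $p\geq1$,
\[
x_p\,\E\big[|\si^1|^{2p}-(\si^1\cdot\si^2)^p\big]=\frac1N\partial_p\E\log Z_N(x)\longrightarrow\partial_pF(x).
\]
All moments of $\si^1\cdot\si^2$ therefore converge. By uniqueness in \eqref{e.nu}, the limit law $\bar\mu$ satisfies $(d-r)\bar\mu(\d r)=\nu(\d r)$. This proves (1).

For (2), take $\delta$ from Lemma~\ref{l.random} and Theorem~\ref{t.ultra}, and let $\mathcal D\subset B_N^3$ be the set of $(\eps,\delta)$-defects. If $G_N^{\otimes3}(\mathcal D)\ge e^{-\delta N/2}$, then the first $e^{\delta N}/N$ samples contain a defect with conditional probability tending to one. By \eqref{e.samples},
\[
\P\big(G_N^{\otimes3}(\mathcal D)\ge e^{-\delta N/2}\big)\longrightarrow0.
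\]
Unless $P_N^{\otimes3}(\mathcal D)=0$, the variable $\log G_N^{\otimes3}(\mathcal D)$ is a difference of two logarithms of partition functions whose Hamiltonians are Gaussian with variance $O(N)$. By Gaussian concentration, it is at most $-\delta N/4$ w.o.p. Decreasing $\delta$ proves (2).

Finally, (3) follows from Theorem~\ref{t.count}, Lemma~\ref{l.random} and \eqref{e.samples}, applied with $\delta=(1\pm\iota)\kappa$ for small $\iota>0$.
\end{proof}

\end{document}
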